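\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pos}{\operatorname{pos}}
\allowdisplaybreaks

\title{Optimal Locality via Perturbation Analysis:\\ Covering, Packing, and Dominating Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far the nodes of a network must see in order to solve a covering or packing linear program approximately. If every row and column has at most $\Delta$ nonzero entries, an $\alpha$-approximation takes
\[
\Theta\!\left(\Big(\frac{\log\Delta}{\log(\alpha\log\Delta)}\Big)^{2}\right)
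\]
rounds in the LOCAL model, for all $\alpha$ between any constant above $1$ and $\Delta^{1/5}$. In particular, $\Theta((\log\Delta/\log\log\Delta)^2)$ rounds are necessary and sufficient for a constant approximation of these programs, and for an $O(\log\Delta)$-approximation of minimum dominating set. This closes the gap between the $\Omega(\log\Delta/\log\log\Delta)$ and $O(\log^2\Delta)$ bounds of Kuhn, Moscibroda, and Wattenhofer by improving both. In terms of the number of nodes $n$, we raise the lower bound for polylogarithmic approximation from $\Omega((\log n/\log\log n)^{1/2})$ to $\Omega((\log n/\log\log n)^{2/3})$. Our upper-bound proof resembles the perturbation analysis of predictive control, with distance in the network taking the place of the prediction horizon.
\end{abstract}

\section{Introduction}\label{sec:intro}

Covering and packing linear programs (LPs) describe many resource allocation tasks in networks. Each node knows only its own row or column of the constraint matrix and must choose its own variable after communicating with nodes nearby. The study of how solution quality depends on such partial information goes back to Papadimitriou and Yannakakis \cite{PY}. The standard combinatorial example is minimum dominating set (MDS), for which rounding the LP is the usual route to a logarithmic approximation.

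Algorithms for these problems have long needed a product of at least two logarithms in their running time \cite{LN,BBR,Young,JRS,KW}. The best general bounds in terms of the degree $\Delta$ that we know of are due to Kuhn, Moscibroda, and Wattenhofer (KMW) \cite{KMW04,KMW06,KMW16}. For $0/1$ data, they compute a $(1+\varepsilon)$-approximation in $O(\varepsilon^{-4}\log^2\Delta)$ rounds, and they show that even a polylogarithmic approximation needs $\Omega(\log\Delta/\log\log\Delta)$ rounds. For a budget of $k$ rounds, their algorithm has ratio $\Delta^{O(1/\sqrt k)}$ and their lower bound is $\Delta^{\Omega(1/k)}/k$. In terms of $n$, their bounds are $O(\log n)$ and $\Omega(\sqrt{\log n/\log\log n})$ rounds. Later work improved the dependence on $\varepsilon$ \cite{AO,MRWZ} and simplified the lower bound \cite{CL}. Other lower bounds for MDS grow with $n$ at fixed $\Delta$ \cite{ChangLi,FHY}, so they concern ratios below those obtained by rounding the LP.

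A similar question arises in control, where decisions are arranged in time and a controller sees only a few steps ahead. Lin, Hu, Qu, Li, and Wierman \cite{LHQLW}, building on \cite{LHSSQW}, answer it in three steps. They bound the response of an optimal solution to a perturbation, deduce a bound on the per-step error against the clairvoyant optimum, and sum these errors into a regret bound. They also give an example in which a chain of active constraints carries a perturbation across the whole horizon without decay. The lesson is that the lookahead a problem needs is set by how far its perturbations travel. Perturbation bounds on general graphs appear in \cite{SAZ}.

Two obstacles stand in the way of answering this question for LPs. First, those perturbation bounds assume second-order and constraint regularity conditions that covering LPs need not satisfy. We therefore prove the estimates we need from scratch. Second, the KMW lower bound comes from vertex cover and matching, and for constant approximations of vertex cover it is already tight in $\Delta$ \cite{BCS}. A stronger bound has to exploit large row degrees and large column degrees together.

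\textbf{Contributions.} We determine the round complexity in terms of $\Delta$ up to a constant factor (Theorems~\ref{thm:lp} and~\ref{thm:mds}, and Table~\ref{tab:results}).

Our upper bound (Section~\ref{sec:pipeline}) comes from a three-step pipeline. Step 1 is a local perturbation bound: violated constraints can be repaired quickly, at a cost that is a large multiple of their dual weight. Step 2 bounds the per-step error of an algorithm that first plans and then repairs. Step 3 shows that these errors telescope to a small regret, so the large multiple does not reach the approximation ratio. The resulting algorithm is deterministic, and its running time depends on neither $n$ nor the sizes of the coefficients.

Our lower bound (Section~\ref{sec:lower}) runs the argument in the opposite direction. We build a chain of $m^2$ groups of constraints along which a perturbation keeps its full effect on the optimum, while information about it advances by only one link every two rounds. The main difficulty is to keep the degrees small. Each link multiplies a degree by a factor $\beta$ that exceeds the approximation ratio, which would suggest degree $\beta^{m^2}$. We show that the growth of the row degree can be restarted at the price of a single factor $\beta$ in the column degree. This fits $m^2$ links into degree $\beta^{O(m)}$.

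\section{Preliminaries}\label{sec:prelim}

Let $A$ be a nonnegative matrix in which every row and every column has between $1$ and $\Delta$ nonzero entries, with $\Delta\ge2$. Write $|x|$ for the sum of the entries of a nonnegative vector. The \emph{covering LP} and its dual \emph{packing LP} are
\begin{equation}\label{eq:lp}
\min\{|x| : Ax\ge\one,\ x\ge0\}
\qquad\text{and}\qquad
\max\{|y| : A^\top y\le\one,\ y\ge0\}.
\end{equation}
Their common value is $\OPT$. General positive costs and right-hand sides can be scaled into $A$. We write $i\sim j$ if $A_{ij}>0$.

A \emph{dominating set} of a graph is a set of nodes that contains or is adjacent to every node. In MDS we seek a smallest such set in a graph of maximum degree at most $\Delta$.

\begin{table}[ht]
\centering\small
\caption{Round complexity before and after this paper. Earlier bounds are from \cite{KMW16}.}\label{tab:results}
\renewcommand{\arraystretch}{1.7}
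\begin{tabular}{ll|cc|c}
\toprule
Problem & Ratio & Earlier lower bound & Earlier upper bound & This paper\\
\midrule
LPs \eqref{eq:lp} & constant $>1$ & $\Omega\big(\frac{\log\Delta}{\log\log\Delta}\big)$ & $O(\log^2\Delta)$ & $\Theta\big((\frac{\log\Delta}{\log\log\Delta})^2\big)$\\
MDS & $O(\log\Delta)$ & $\Omega\big(\frac{\log\Delta}{\log\log\Delta}\big)$ & $O(\log^2\Delta)$ & $\Theta\big((\frac{\log\Delta}{\log\log\Delta})^2\big)$\\
MDS & $O(\log n)$ & $\Omega\big((\frac{\log n}{\log\log n})^{1/2}\big)$ & $O(\log n)$ & $\Omega\big((\frac{\log n}{\log\log n})^{2/3}\big)$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Local Algorithms}

We work in the LOCAL model. The $n$ nodes have distinct identifiers and know $\Delta$ and $n$. In each round, every node may send an arbitrary message to each neighbor. For MDS, the network is the input graph. For \eqref{eq:lp}, it is the bipartite graph that joins row $i$ to column $j$ when $i\sim j$. Each node knows whether it is a row or a column, and it knows its own entries of $A$. Column $j$ outputs $x_j$, and row $i$ outputs $y_i$.

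\begin{definition}\label{def:approx}
A deterministic or randomized algorithm is an $\alpha$-approximation if its output is always feasible and its expected objective value is at most $\alpha$ times the optimum (for packing, at least the optimum divided by $\alpha$).
\end{definition}

For MDS, this also covers algorithms that fail with probability at most $1/(\Delta+1)$. In one more round the undominated nodes can join the set, which raises the expected ratio by at most $1$ because the optimum is at least $n/(\Delta+1)$.

The lower bound uses one property of the model. After $k$ rounds, the distribution of a node's output is determined by the ball of radius $k+1$ around it, with its inputs, identifiers, and port numbers. This remains true with shared randomness.

\section{The Pipeline: Fast Local Algorithms via Perturbation Analysis}\label{sec:pipeline}

We first describe the algorithm and its per-step error, and then give the three steps of the analysis.

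\subsection{Plans, Repairs, and the Per-Step Error}

The algorithm maintains a feasible packing $y^t$, which serves as a vector of prices on the rows. In phase $t$ it forms a \emph{plan} $p^t$ and adds a \emph{repair} $u^t$ for the rows that the plan misses. Rows that are still missed have their prices multiplied by a large factor $K$. The repair also grows in steps of a factor $K$, so both of the nested loops are shorter by a factor $\log K$ than with constant steps. The plan moves in small steps. It can afford to do so because it is carried from each phase to the next without being restarted.

Fix $\varepsilon\in(0,1/10]$ and $K\ge3$, and set
\begin{equation}\label{eq:params}
\theta=\frac{\varepsilon}{K},\quad
\Lambda=\frac{K(K+1)}{\varepsilon^2},\quad
\eta=\frac{\varepsilon}{\Lambda},\quad
T=\Big\lceil\frac{\ln\Delta}{\varepsilon\ln K}\Big\rceil,\quad
L=\Big\lceil\frac{\ln(2\Lambda\Delta^2)}{\varepsilon\eta T}\Big\rceil .
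\end{equation}
Let $I_t=\{(t-1)L+1,\dots,tL\}$ be the set of planning steps in phase $t$. The subroutine \textsc{Repair} is supplied by Lemma~\ref{lem:repair}.

\begin{algorithm}[ht]
\caption{Plan and repair}\label{alg:main}
\begin{algorithmic}[1]
\State $y^1_i\gets 1/(\Delta\max_jA_{ij})$ for each row $i$, and $\xi^1_j\gets\frac1\Delta\sum_{i\sim j}y^1_i$ for each column $j$
\For{$t=1,\dots,T$}
  \For{$s\in I_t$ in increasing order}
    \State $z^s_i\gets\Lambda y^t_i$ if $(A\xi^s)_i<1$, and $z^s_i\gets0$ otherwise
    \State $\xi^{s+1}_j\gets\xi^s_j\,\big(1+\eta((A^\top z^s)_j-1)\big)$
  \EndFor
  \State $p^t\gets\frac1L\sum_{s\in I_t}\xi^s$ and $U_t\gets\{i:(Ap^t)_i<1-\varepsilon\}$
  \State $u^t\gets\textsc{Repair}(w^t)$, where $w^t$ equals $y^t$ on $U_t$ and $0$ elsewhere
  \State $V_t\gets\{i\in U_t:(Au^t)_i<1\}$
  \State $y^{t+1}_i\gets Ky^t_i$ if $i\in V_t$, and $y^{t+1}_i\gets(1-\varepsilon)y^t_i$ otherwise
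\EndFor
\State Output $\hat x=\frac{1}{(1-4\varepsilon)T}\sum_{t=1}^T(p^t+u^t)$ and $\hat y=\frac{\bar z+\varepsilon y^1}{1+5\varepsilon}$, where $\bar z=\frac1{LT}\sum_{s=1}^{LT}z^s$
\end{algorithmic}
\end{algorithm}

Several ingredients are familiar. Reweighting violated constraints goes back to Clarkson \cite{Clarkson}, and raising heavily loaded columns geometrically is used in \cite{KW,KMW06}. A multiplicative learner backed by a separate covering step appears in online set cover \cite{GKL}. Here these are combined so that coarse steps determine the running time and fine steps determine the accuracy.

We compare each phase with the clairvoyant optimum $x^*$, an optimal cover computed from the whole matrix.

\begin{definition}\label{def:error}
The per-step error in phase $t$ is $e_t=|p^t|+|u^t|-\OPT$. The stage cost of phase $t$ is the convex function
\[
f_t(\xi)=|\xi|+\Lambda\sum_i y^t_i\,\big(1-(A\xi)_i\big)_+ .
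\]
\end{definition}

Since $x^*$ is feasible, $f_t(x^*)=\OPT$ whatever the prices are.

\subsection{Three Steps from a Perturbation Bound to an Approximation Ratio}

\textbf{Step 1: Prove a local perturbation bound.} Suppose the demands of some rows are raised from $0$ to $1$, and measure this perturbation by the total price of those rows. It can be absorbed by a local response of proportional size, apart from a residual that puts little load on every column.

\begin{lemma}\label{lem:repair}
Given row weights $w\ge0$, a deterministic algorithm \textsc{Repair} computes in $O(\lceil\log_K\Delta\rceil)$ rounds a vector $u\ge0$ such that
\[
|u|\le\frac{K+1}{\theta}\,|w|
\qquad\text{and}\qquad
\sum_{i:\,(Au)_i<1}A_{ij}w_i<\theta\quad\text{for every column }j .
\]
\end{lemma}

The proof is in Appendix~\ref{app:repair}.

\textbf{Step 2: Control the error of each phase.} The bound on the residual keeps the prices feasible, which limits how often a row can be missed. The bound on $|u|$ lets the penalty in $f_t$ pay for the repair.

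\begin{lemma}\label{lem:step}
The vectors $y^1,\dots,y^{T+1}$ are feasible packings and satisfy $y^t\le\Delta y^1$. The output $\hat x$ is a feasible cover. These statements hold for any choice of nonnegative plans $p^t$. For the plans of Algorithm~\ref{alg:main},
\[
e_t\le\frac1L\sum_{s\in I_t}\big(f_t(\xi^s)-f_t(x^*)\big).
\]
\end{lemma}

The proof is in Appendix~\ref{app:step}.

\textbf{Step 3: Sum the errors.} By Step 2, the total error is at most $1/L$ times the regret of the planning iterates against $x^*$. This regret telescopes across all phases, and the same computation produces the packing.

\begin{lemma}\label{lem:regret}
The output $\hat y$ is a feasible packing, and
\[
\frac1{LT}\sum_{t=1}^T\sum_{s\in I_t}f_t(\xi^s)\le(1+5\varepsilon)\,|\hat y| .
\]
In particular, $\sum_te_t\le5\varepsilon T\cdot\OPT$.
\end{lemma}

The proof is in Appendix~\ref{app:regret}.

\textbf{Summary.} The three steps give a cover and a packing with nearly equal values. By weak duality, each certifies the other.

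\begin{theorem}\label{thm:upper}
Let $K\ge3$ and $\varepsilon\in(0,1/10]$. Deterministic algorithms compute a feasible cover $\hat x$ and a feasible packing $\hat y$ with either of the following guarantees.
\begin{enumerate}
\item[(a)] $|\hat x|\le(1+15\varepsilon)|\hat y|$, in $O\big(\varepsilon^{-1}\lceil\log_K\Delta\rceil^2+\varepsilon^{-4}K^2\log(K\Delta/\varepsilon)\big)$ rounds.
\item[(b)] $|\hat x|\le25K^2|\hat y|$, in $O(\lceil\log_K\Delta\rceil^2)$ rounds.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:upper}. In part (a), the factor $K^2$ multiplies only one logarithm. We may therefore take $K=(\ln\Delta)^{1/4}$ and save a factor of order $(\log\log\Delta)^2$ in the leading term.

\section{Perturbations That Travel Slowly}\label{sec:lower}

We now construct instances on which no algorithm is faster. All of them are $0/1$ matrices, which we view as bipartite graphs.

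\subsection{A Chain of Constraints}

Fix integers $m\ge2$ and $\beta\ge3$. The nodes are divided into \emph{types}, and the types into \emph{stages} $q=1,\dots,m$. Each type has a \emph{size} $\nu$ and a \emph{position} along the chain. Stage $q$ consists of the following types:
\[
\begin{array}{llll}
\text{column type } S_{q,0}: & \nu=1, & \pos=0, & \\[2pt]
\text{column types } S_{q,a}: & \nu=(\beta-1)\beta^{a-1}, & \pos=(q-1)m+a, & 1\le a\le m,\\[2pt]
\text{row types } E_{q,a}: & \nu=(\beta-1)^{q-1}, & \pos=(q-1)m+a+1, & 0\le a\le m-1.
\end{array}
\]
Note that $\sum_{a\le b}\nu(S_{q,a})=\beta^b$. The \emph{density} between a row type $E$ and a column type $S$ is $W(E,S)=1+Z(E,S)\ge0$. The matrix $Z$ is zero except for the \emph{links} inside a stage,
\begin{equation}\label{eq:link}
Z(E_{q,a},S_{q,a})=\frac{\nu(S_{q,a+1})}{\nu(S_{q,a})},\qquad Z(E_{q,a},S_{q,a+1})=-1\qquad(0\le a<m),
\end{equation}
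and the \emph{restarts} between stages, for $q<m$,
\begin{equation}\label{eq:restart}
Z(E_{q+1,0},S_{q,a})=-1\quad(0\le a<m),\qquad Z(E_{q+1,0},S_{q,m})=\frac1{\beta-1}.
\end{equation}
The ratio in \eqref{eq:link} is $\beta-1$ for $a=0$ and $\beta$ for $a\ge1$. Hence $W(E_{q,a},S_{q,a})\ge\beta$, and $S_{q,a}$ covers $E_{q,a}$ cheaply.

The \emph{covering instance} has the types above. The \emph{packing instance} has one more row type $E_*$, with size $1$, position $0$, and $Z(E_*,\cdot)=0$. Both instances also contain row nodes called \emph{hubs}, whose purpose is to dominate the columns. Hubs form a separate type with no size or position.

\begin{lemma}\label{lem:graph}
Let $D=m\beta^{m+1}$. Each of the two instances is realized by a simple bipartite graph with maximum degree $D$, girth at least $4m^2$, and at most $D^{4m^2}$ nodes, which has the following properties for some integer $N\ge1$.
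\begin{enumerate}
\item[(a)] Each type $\tau$ other than the hubs has $\beta N\nu(\tau)$ nodes. A node of row type $E$ has $W(E,S)\nu(S)$ neighbors of column type $S$, and a node of type $S$ has $W(E,S)\nu(E)$ neighbors of type $E$.
\item[(b)] There are $N$ hubs. Each column is adjacent to one hub, and each hub has $\beta\nu(S)$ neighbors of type $S$.
\item[(c)] For each row type $E_{q,a}$, there is a set $C_{q,a}$ of $N$ columns that contains a neighbor of every node of type $E_{q,a}$ and of every hub.
\end{enumerate}
\end{lemma}

The proof, in Appendix~\ref{app:graph}, uses graph lifts as in \cite{KMW16,CL}.

To see the perturbation at work, ignore the hubs and suppose that the covering instance had one more row type $E_{m+1,0}$, of size $(\beta-1)^m$, attached to stage $m$ by \eqref{eq:restart}. The graph would then be biregular, and the uniform cover, of cost $\beta N$, would be optimal. Removing this one type at the far end of the chain lowers the optimum to at most $m^2N$. As we show next, an algorithm can profit from the change only if it treats the two types at the near end, $S_{1,0}$ and $S_{1,1}$, differently.

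\subsection{From Propagation Speed to Approximation Loss}

The perturbation bound for this instance says that the defect at position $m^2$ has no effect on what a node sees until it has had time to travel along the chain. This is so even though almost all pairs of row and column types are adjacent.

\begin{lemma}\label{lem:speed}
In either instance, nodes of the same type have isomorphic balls of radius $2m^2-1$. Moreover, for $1\le h\le m^2$ and $r=2(m^2-h)$:
\begin{enumerate}
\item[(a)] all row nodes of position at most $h$ have isomorphic balls of radius $r$;
\item[(b)] within each stage, all column nodes of position at most $h-1$ have isomorphic balls of radius $r+1$.
\end{enumerate}
The isomorphisms preserve the center and map rows to rows.
\end{lemma}

The proof is in Appendix~\ref{app:speed}. It follows that a local algorithm gives $S_{1,0}$ and $S_{1,1}$ the same expected value, and likewise $E_*$ and $E_{1,0}$. The clairvoyant solution separates these types. Summing the resulting error over the nodes gives the lower bound, which we prove in Appendix~\ref{app:lower}.

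\begin{theorem}\label{thm:lower}
Let $m\ge2$, $\beta\ge3$, and $D=m\beta^{m+1}$. For each of the covering LP, the packing LP, and MDS, there is an unweighted instance of maximum degree $D$ with at most $D^{4m^2}$ nodes on which no algorithm that runs for at most $2m^2-4$ rounds has approximation ratio less than $\beta/(m^2+1)$.
\end{theorem}

\section{Linear Programs and Dominating Sets}\label{sec:main}

Choosing parameters in Theorems~\ref{thm:upper} and~\ref{thm:lower} gives our main results. Their proofs are in Appendix~\ref{app:main}. In the first two, the complexity is the worst case over networks of all sizes with degree at most $\Delta$.

\begin{theorem}\label{thm:lp}
Fix $\delta>0$. For all sufficiently large $\Delta$ and all $\alpha\in[1+\delta,\Delta^{1/5}]$, the round complexity of $\alpha$-approximating the covering LP, and that of $\alpha$-approximating the packing LP, is
\[
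\Theta\!\left(\Big(\frac{\log\Delta}{\log(\alpha\log\Delta)}\Big)^{2}\right).
\]
The implied constants depend only on $\delta$. The upper bound is deterministic and allows arbitrary nonnegative coefficients. The lower bound holds for randomized algorithms and $0/1$ matrices.
\end{theorem}

\begin{theorem}\label{thm:mds}
Fix $\delta>0$. For all sufficiently large $\Delta$ and all $\alpha\in[(1+\delta)\ln\Delta,\Delta^{1/5}]$, the randomized round complexity of $\alpha$-approximating MDS is $\Theta((\log\Delta/\log\alpha)^2)$.
\end{theorem}

\begin{theorem}\label{thm:n}
Fix $c>0$. On networks with between $n/2$ and $n$ nodes, a $(\ln n)^c$-approximation of the covering LP, the packing LP, or MDS requires $\Omega((\log n/\log\log n)^{2/3})$ rounds.
\end{theorem}

Thus the square root in the KMW guarantee $\Delta^{O(1/\sqrt k)}$ cannot be removed. Two questions are not settled here. The complexity in terms of $n$ still lies between the bound of Theorem~\ref{thm:n} and $O(\log n)$, and we do not determine the best dependence on $\delta$ as $\delta\to0$.

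\begin{thebibliography}{99}\small
\bibitem{PY} C. H. Papadimitriou and M. Yannakakis. Linear programming without the matrix. \emph{STOC}, 1993.
\bibitem{LN} M. Luby and N. Nisan. A parallel approximation algorithm for positive linear programming. \emph{STOC}, 1993.
\bibitem{BBR} Y. Bartal, J. W. Byers, and D. Raz. Global optimization using local information with applications to flow control. \emph{FOCS}, 1997.
\bibitem{Young} N. E. Young. Sequential and parallel algorithms for mixed packing and covering. \emph{FOCS}, 2001.
\bibitem{JRS} L. Jia, R. Rajaraman, and T. Suel. An efficient distributed algorithm for constructing small dominating sets. \emph{Distributed Computing}, 15, 2002.
\bibitem{KW} F. Kuhn and R. Wattenhofer. Constant-time distributed dominating set approximation. \emph{Distributed Computing}, 17, 2005.
\bibitem{KMW04} F. Kuhn, T. Moscibroda, and R. Wattenhofer. What cannot be computed locally! \emph{PODC}, 2004.
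\bibitem{KMW06} F. Kuhn, T. Moscibroda, and R. Wattenhofer. The price of being near-sighted. \emph{SODA}, 2006.
\bibitem{KMW16} F. Kuhn, T. Moscibroda, and R. Wattenhofer. Local computation: Lower and upper bounds. \emph{Journal of the ACM}, 63(2), 2016.
\bibitem{AO} Z. Allen-Zhu and L. Orecchia. Using optimization to break the epsilon barrier: A faster and simpler width-independent algorithm for solving positive linear programs in parallel. \emph{SODA}, 2015.
\bibitem{MRWZ} M. W. Mahoney, S. Rao, D. Wang, and P. Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\widetilde O(\epsilon^{-3})$ time. \emph{ICALP}, 2016.
\bibitem{CL} C. Coupette and C. Lenzen. A breezing proof of the KMW bound. \emph{SOSA}, 2021.
\bibitem{ChangLi} Y.-J. Chang and Z. Li. The complexity of distributed approximation of packing and covering integer linear programs. \emph{PODC}, 2023.
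\bibitem{FHY} N. Fleming, M. Hopkins, and Y. Yoshida. Non-signaling locality lower bounds for dominating set. Preprint, 2026.
\bibitem{LHQLW} Y. Lin, Y. Hu, G. Qu, T. Li, and A. Wierman. Bounded-regret MPC via perturbation analysis: Prediction error, constraints, and nonlinearity. \emph{NeurIPS}, 2022.
\bibitem{LHSSQW} Y. Lin, Y. Hu, G. Shi, H. Sun, G. Qu, and A. Wierman. Perturbation-based regret analysis of predictive control in linear time varying systems. \emph{NeurIPS}, 2021.
\bibitem{SAZ} S. Shin, M. Anitescu, and V. M. Zavala. Exponential decay of sensitivity in graph-structured nonlinear programs. \emph{SIAM Journal on Optimization}, 32(2), 2022.
\bibitem{BCS} R. Bar-Yehuda, K. Censor-Hillel, and G. Schwartzman. A distributed $(2+\epsilon)$-approximation for vertex cover in $O(\log\Delta/\epsilon\log\log\Delta)$ rounds. \emph{Journal of the ACM}, 64(3), 2017.
\bibitem{Clarkson} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42(2), 1995.
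\bibitem{GKL} A. Gupta, G. Kehne, and R. Levin. Random order online set cover is as easy as offline. \emph{FOCS}, 2021.
\bibitem{ES} P. Erd\H{o}s and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12, 1963.
\bibitem{Angluin} D. Angluin. Local and global properties in networks of processors. \emph{STOC}, 1980.
\end{thebibliography}

\appendix

\section{Notation Summary}

\begin{center}\small
\begin{tabular}{c|l}
\toprule
Notation & Meaning\\
\midrule
$y^t$, $p^t$, $u^t$ & Prices, plan, and repair in phase $t$.\\
$\xi^s$, $z^s$ & Planning iterate at step $s$, and the scaled prices of the rows it violates.\\
$U_t$, $V_t$ & Rows missed by the plan, and rows missed by both plan and repair.\\
$K$, $T$, $L$ & Growth factor, number of phases, and planning steps per phase.\\
$E_{q,a}$, $S_{q,a}$ & Row and column types in stage $q$ of the hard instances.\\
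$\nu$, $\pos$ & Size and position of a type.\\
$W=1+Z$ & Density between a row type and a column type.\\
\bottomrule
\end{tabular}
\end{center}

\section{Proof of Lemma \ref{lem:repair}}\label{app:repair}

Each column first chooses a scale $\mu_j$. If $\sum_iA_{ij}w_i<\theta$, set $\mu_j=0$. Otherwise, let $\mu_j$ be the largest $\mu>0$ with
\[
\sum_{i:\,A_{ij}\mu\le1}A_{ij}w_i\ge\theta .
\]
A largest value exists because the left side is a nonincreasing, left-continuous step function of $\mu$ that vanishes for large $\mu$. Letting $\mu$ decrease to $\mu_j$ gives
\begin{equation}\label{eq:mu}
\sum_{i:\,A_{ij}\mu_j<1}A_{ij}w_i<\theta ,
\end{equation}
and this also holds when $\mu_j=0$.

Let $R=\lceil\log_K\Delta\rceil$ and $u^{(0)}_j=\mu_j/\Delta$. Call column $j$ \emph{heavy at step $r$} if
\[
\sum_{i:\,(Au^{(r)})_i<1}A_{ij}w_i\ge\theta .
\]
For $r=0,\dots,R-1$, obtain $u^{(r+1)}$ from $u^{(r)}$ by multiplying the entries of the heavy columns by $K$. Output $u=u^{(R)}$. Each step takes two rounds.

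\emph{The residual.} The vectors $u^{(r)}$ are nondecreasing in $r$. A column that is heavy at step $R$ was therefore heavy at all earlier steps, and it has $u_j=K^R\mu_j/\Delta\ge\mu_j$. Every row with $(Au)_i<1$ then has $A_{ij}\mu_j<1$. By \eqref{eq:mu}, the column is not heavy at step $R$, a contradiction. This proves the second inequality.

\emph{The cost.} By the definition of $\mu_j$, and because each row has at most $\Delta$ nonzero entries,
\[
\theta\,|u^{(0)}|\le\frac1\Delta\sum_j\ \sum_{i:\,A_{ij}\mu_j\le1}w_iA_{ij}\mu_j\le|w| .
\]
Let $J$ be the set of columns that are multiplied at least once, and let $r(j)$ be the last step at which $j\in J$ is heavy. Then $u_j=Ku^{(r(j))}_j$, and heaviness gives
\[
\theta\sum_{j\in J}u_j\le K\sum_iw_i\sum_{j\in J:\ (Au^{(r(j))})_i<1}A_{ij}u^{(r(j))}_j .
\]
Fix a row $i$ whose inner sum is nonempty, and let $r$ be the largest $r(j)$ in that sum. By monotonicity, the inner sum is at most $(Au^{(r)})_i<1$. Hence $\theta\sum_{j\in J}u_j\le K|w|$. The columns outside $J$ keep their initial values, so $\theta|u|\le(K+1)|w|$. \qed

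\section{Proof of Lemma \ref{lem:step}}\label{app:step}

Each term $A_{ij}y^1_i$ is at most $1/\Delta$, so $y^1$ is feasible. If $y^t$ is feasible, Lemma~\ref{lem:repair} gives
\[
(A^\top y^{t+1})_j\le(1-\varepsilon)(A^\top y^t)_j+K\sum_{i\in V_t}A_{ij}y^t_i\le1-\varepsilon+K\theta=1 .
\]
Thus every $y^t$ is feasible, and in particular $y^t_i\le1/\max_jA_{ij}=\Delta y^1_i$.

Suppose row $i$ lies in $V_t$ for exactly $v$ phases. Then
\[
K^v(1-\varepsilon)^T\le y^{T+1}_i/y^1_i\le\Delta .
\]
Using $-\ln(1-\varepsilon)\le2\varepsilon$, $\ln K\ge1$, and the choice of $T$, we obtain
\[
v\le\frac{\ln\Delta+2\varepsilon T}{\ln K}\le3\varepsilon T .
\]
In each other phase, $(A(p^t+u^t))_i\ge1-\varepsilon$. Since $(1-\varepsilon)(1-3\varepsilon)\ge1-4\varepsilon$, it follows that $(A\hat x)_i\ge1$. So far we have used nothing about the plans except that they are nonnegative.

Finally, $(K+1)/\theta=\Lambda\varepsilon$, and $1-(Ap^t)_i>\varepsilon$ for $i\in U_t$. Lemma~\ref{lem:repair} therefore gives
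\[
|u^t|\le\Lambda\varepsilon\sum_{i\in U_t}y^t_i\le\Lambda\sum_iy^t_i\big(1-(Ap^t)_i\big)_+ .
\]
By convexity,
\[
|p^t|+|u^t|\le f_t(p^t)\le\frac1L\sum_{s\in I_t}f_t(\xi^s).
\]
Subtracting $\OPT=f_t(x^*)$ completes the proof. \qed

\section{Proof of Lemma \ref{lem:regret}}\label{app:regret}

\emph{Feasibility.} Fix a column $j$, and write $g_s=(A^\top z^s)_j$ and $b_s=\eta(g_s-1)$. By Lemma~\ref{lem:step}, $0\le g_s\le\Lambda$. Hence $|b_s|\le\varepsilon$, and every $\xi^s_j$ is positive.

The entry $\xi^s_j$ increases only if $g_s>1$. A row with $z^s_i>0$ has $A_{ij}\xi^s_j<1$, so at such a step
\[
\xi^s_j<\sum_iA_{ij}\xi^s_jz^s_i\le\sum_{i\sim j}z^s_i\le\Lambda\Delta\sum_{i\sim j}y^1_i=\Lambda\Delta^2\xi^1_j .
\]
An increase multiplies the entry by at most $2$. It follows that $\xi^s_j\le2\Lambda\Delta^2\xi^1_j$ for all $s\le LT+1$, and so
\[
\sum_{s=1}^{LT}\ln(1+b_s)\le\ln(2\Lambda\Delta^2)\le\varepsilon\eta LT .
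\]
Since $|b_s|\le\varepsilon\le1/2$, we also have
\[
\ln(1+b_s)\ge b_s-b_s^2\ge\eta(g_s-1)-\varepsilon\eta(g_s+1).
\]
Summing over $s$ and dividing by $\eta LT$ gives $(1-\varepsilon)(A^\top\bar z)_j\le1+2\varepsilon$, which implies $(A^\top\bar z)_j\le1+4\varepsilon$. Together with $A^\top y^1\le\one$, this shows that $\hat y$ is feasible.

\emph{The regret.} For $s\in I_t$, the definition of $z^s$ and the update rule give
\[
f_t(\xi^s)=|\xi^s|+|z^s|-(z^s)^\top A\xi^s=|z^s|+\frac{|\xi^s|-|\xi^{s+1}|}{\eta}.
\]
The last term telescopes over all $LT$ steps. We have $|\xi^1|\le|y^1|$ because each row has at most $\Delta$ nonzero entries, and $\eta LT\ge1/\varepsilon$ by \eqref{eq:params}. Therefore
\[
\frac1{LT}\sum_{t=1}^T\sum_{s\in I_t}f_t(\xi^s)\le|\bar z|+\frac{|\xi^1|}{\eta LT}\le|\bar z|+\varepsilon|y^1|=(1+5\varepsilon)|\hat y| .
\]
The bound on $\sum_te_t$ follows from Lemma~\ref{lem:step} and $|\hat y|\le\OPT$. \qed

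\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

For (a), run Algorithm~\ref{alg:main}. By Lemmas~\ref{lem:step} and~\ref{lem:regret}, both outputs are feasible, and
\[
|\hat x|\le\frac{1+5\varepsilon}{1-4\varepsilon}\,|\hat y|\le(1+15\varepsilon)|\hat y| ,
\]
where the last inequality uses $\varepsilon\le1/10$. Each planning step takes two rounds, so the total is $O(T\lceil\log_K\Delta\rceil+LT)$ rounds. By \eqref{eq:params},
\[
T=O(\varepsilon^{-1}\lceil\log_K\Delta\rceil)
\qquad\text{and}\qquad
LT\le T+\varepsilon^{-2}\Lambda\ln(2\Lambda\Delta^2).
\]
Substituting the value of $\Lambda$ gives the stated bound.

For (b), take $\varepsilon=1/10$, omit the planning steps, and set $p^t=0$. Keep the formula for $\hat x$, and output $\hat y=\frac1T\sum_{t=1}^Ty^t$. Both are feasible by Lemma~\ref{lem:step}. Lemma~\ref{lem:repair} gives $|u^t|\le10K(K+1)|y^t|$, so
\[
|\hat x|\le\tfrac{50}{3}K(K+1)|\hat y|\le25K^2|\hat y| .
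\]
The number of rounds is $O(T\lceil\log_K\Delta\rceil)=O(\lceil\log_K\Delta\rceil^2)$. \qed

\section{Proof of Lemma \ref{lem:graph}}\label{app:graph}

\emph{A multigraph with $N=1$.} Take $\beta\nu(\tau)$ nodes of each type $\tau$. The prescribed degrees are integers. Indeed, the only fractional density is $W(E_{q+1,0},S_{q,m})=\beta/(\beta-1)$, and the sizes of both of these types are divisible by $\beta-1$.

For each pair $(E,S)$, the two types have the same total number of half-edges for that pair, namely $\beta W(E,S)\nu(E)\nu(S)$. We can therefore match them. For a pair $(E_{q,a},S_{q,a})$, the density is at least $\beta$, so we first place a complete bipartite graph and then match the remaining half-edges. Finally, we join one hub to every column. Call the resulting bipartite multigraph $H$. Counting neighbors with multiplicity, it satisfies (a)--(c) with $N=1$, where $C_{q,a}$ is any single node of type $S_{q,a}$.

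The hub has degree $m\beta^{m+1}=D$, which is the number of columns. By identity \eqref{eq:rowsum} in Appendix~\ref{app:speed}, every other row has degree $m\beta^m$. The sizes of the row types sum to at most
\[
1+m\sum_{q=1}^m(\beta-1)^{q-1}\le1+m\beta^{m-1}.
\]
All densities are at most $\beta+1$, so a column has degree at most $1+(\beta+1)(1+m\beta^{m-1})\le D$. The same expression bounds the number of rows. Thus $H$ has maximum degree $D$ and at most $2D$ nodes.

\emph{A lift of large girth.} Erd\H{o}s and Sachs \cite{ES} proved that, for all $D,g\ge3$, there is a $D$-regular graph of girth at least $g$ with at most $4\sum_{l=1}^{g-2}(D-1)^l\le4D^{g-2}$ nodes. Take $g=4m^2$, and let $B$ be the bipartite double cover of such a graph. Then $B$ is $D$-regular and bipartite, has girth at least $4m^2$, and has $N\le8D^{4m^2-2}$ nodes.

By K\H{o}nig's theorem, both $H$ and $B$ have proper edge colorings with $D$ colors. In $B$, each color $\kappa$ is a perfect matching. Write $\kappa(b)$ for the partner of $b$ in this matching. Define $G$ on $V(H)\times V(B)$ as follows: for each edge $vv'$ of $H$ with color $\kappa$ and each $b\in V(B)$, join $(v,b)$ to $(v',\kappa(b))$. Give $(v,b)$ the type of $v$.

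The edges at $(v,b)$ correspond one to one to the edges at $v$. Hence $G$ satisfies (a)--(c), with each $C_{q,a}$ replaced by $C_{q,a}\times V(B)$. A cycle in $G$, including a pair of parallel edges, projects to a closed walk in $B$ whose consecutive edges have different colors. Such a walk never backtracks, so it contains a cycle. Thus $G$ is simple and has girth at least $4m^2$. It has at most $16D^{4m^2-1}\le D^{4m^2}$ nodes. \qed

\section{Proof of Lemma \ref{lem:speed}}\label{app:speed}

\emph{Row and column sums.} For every row type $E$ other than the hubs, and every stage $q$,
\begin{equation}\label{eq:rowsum}
\sum_{a=0}^mZ(E,S_{q,a})\,\nu(S_{q,a})=0 .
\end{equation}
For a link \eqref{eq:link}, the sum is $\nu(S_{q,a+1})-\nu(S_{q,a+1})$. For a restart \eqref{eq:restart}, it is $-\beta^{m-1}+\beta^{m-1}$. In all other cases every term is zero.

Next we compute $\sum_EZ(E,S_{q,a})\nu(E)$. Let $\rho=(\beta-1)^{q-1}$ be the size of the row types in stage $q$. The contributions are:
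\[
\begin{array}{c|c|c}
 & \text{links of stage }q & \text{restart }E_{q+1,0}\text{, if }q<m\\ \hline
a=0 & (\beta-1)\rho & -(\beta-1)\rho\\
1\le a<m & \beta\rho-\rho & -(\beta-1)\rho\\
a=m & -\rho & \rho
\end{array}
\]
The sum is $0$ for all $a$ when $q<m$, and it is $(\beta-1)\rho$ for all $a<m$ when $q=m$. Consequently:
\begin{equation}\label{eq:colsum}
\text{within each stage, all column types other than $S_{m,m}$ have the same degree.}
\end{equation}

\emph{Labels determine balls.} We use the standard relation between color refinement and covering trees \cite{Angluin}, and include its proof. Let $\chi_0(v)$ record whether $v$ is a row or a column. Let $\chi_{r+1}(v)$ consist of $\chi_0(v)$ and the multiset of labels $\chi_r$ of the neighbors of $v$. By induction, $\chi_{r+1}(v)$ determines $\chi_r(v)$. By Lemma~\ref{lem:graph}(a,b), every $\chi_r$ is constant on each type.

For $r\le2m^2-1$, all balls of radius $r$ are trees. For adjacent nodes $v$ and $v'$, consider the branch of depth $r$ that is rooted at $v$ and points away from $v'$. We claim that $\chi_r(v)$ and $\chi_r(v')$ determine it up to isomorphism. This is clear for $r=0$. For $r\ge1$, the labels $\chi_{r-1}$ of the children of $v$ are obtained from the multiset in $\chi_r(v)$ by deleting one copy of $\chi_{r-1}(v')$. By induction, these labels and $\chi_{r-1}(v)$ determine the branches at the children, which proves the claim. Applying the claim at every neighbor of a node $v$ shows that $\chi_r(v)$ determines the ball of radius $r$ around $v$.

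It therefore suffices to prove (a) for $\chi_r$ and (b) for $\chi_{r+1}$. We use downward induction on $h$. Statement (a) holds for $h=m^2$, since then $r=0$. In the two steps below, $M_q$ denotes the set of column types in stage $q$ with position at most $h-1$. It always contains $S_{q,0}$.

\emph{Statement (a) for $h$ implies (b) for $h$.} Fix $q$. If $M_q=\{S_{q,0}\}$, there is nothing to prove, so assume $S_{q,1}\in M_q$. Then $h\ge(q-1)m+2$. We claim that $Z(E,\cdot)$ is constant on $M_q$ for every row type $E$ with $\pos(E)>h$. There are three cases.
\begin{itemize}
\item If $E=E_{q,a}$, then $(q-1)m+a\ge h$, and in particular $a\ge2$. Neither $S_{q,a}$ nor $S_{q,a+1}$ lies in $M_q$, so $Z(E,\cdot)=0$ on $M_q$.
\item If $E=E_{q+1,0}$, then $qm\ge h$. Thus $S_{q,m}\notin M_q$, and $Z(E,\cdot)=-1$ on $M_q$.
\item Otherwise, $Z(E,\cdot)$ vanishes on all of stage $q$.
\end{itemize}
All columns with types in $M_q$ therefore have the same number of neighbors in each row type of position greater than $h$. Each of them is adjacent to one hub. They also have the same total degree, by \eqref{eq:colsum} and because $\pos(S_{m,m})=m^2>h-1$. By subtraction, they have the same number of neighbors of position at most $h$. By (a), all such neighbors have the same label $\chi_r$. Hence $\chi_{r+1}$ is constant on $M_q$.

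\emph{Statement (b) for $h\ge2$ implies (a) for $h-1$.} Let $E$ be a row type with $\pos(E)\le h-1$. By \eqref{eq:link} and \eqref{eq:restart}, $Z(E,S)\ne0$ implies $\pos(S)\le\pos(E)$. So a node of type $E$ has exactly $\nu(S)$ neighbors in each column type $S$ outside $\bigcup_qM_q$. By \eqref{eq:rowsum}, it has exactly $\sum_{S\in M_q}\nu(S)$ neighbors with types in $M_q$. None of these numbers depends on $E$. By (b), $\chi_{r+1}$ is constant on each $M_q$, so $\chi_{r+2}$ is the same for all such $E$. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Take the graph from Lemma~\ref{lem:graph}. Assign the identifiers by a uniformly random permutation, and order the ports at each node independently and uniformly. An approximation guarantee holds for every such assignment, so it also holds on average.

Consider an algorithm that runs for at most $2m^2-4$ rounds. Two nodes with isomorphic balls of radius $2m^2-3$ see identically distributed labeled balls, so their outputs have the same distribution. We may assume that the expected outputs are finite, since otherwise the ratio is infinite. By Lemma~\ref{lem:speed}, the expected output of a node depends only on its type $\tau$. Call it $\pi(\tau)$. Part (b) with $h=2$, and part (a) with $h=1$ in the packing instance, give
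\begin{equation}\label{eq:equal}
\pi(S_{1,0})=\pi(S_{1,1})
\qquad\text{and}\qquad
\pi(E_*)=\pi(E_{1,0}).
\end{equation}

\emph{Covering.} Use the covering instance. The only nonzero entries of $Z(E_{1,0},\cdot)$ are at $S_{1,0}$ and $S_{1,1}$. By \eqref{eq:rowsum} and \eqref{eq:equal}, the expected coverage of a row of type $E_{1,0}$ is
\begin{equation}\label{eq:coverage}
\sum_SW(E_{1,0},S)\,\nu(S)\,\pi(S)=\sum_S\nu(S)\,\pi(S).
\end{equation}
Feasibility makes this at least $1$. The expected cost is $\beta N\sum_S\nu(S)\pi(S)$, so it is at least $\beta N$. The union of the sets $C_{q,a}$ is a cover of cost at most $m^2N$. The ratio is at least $\beta/m^2$.

\emph{Dominating set.} Use the same graph, and let a node output $1$ if it joins the set and $0$ otherwise. A node of type $E_{1,0}$ must be dominated, so \eqref{eq:coverage} gives
\[
\pi(E_{1,0})+\sum_S\nu(S)\pi(S)\ge1 .
\]
Since $\nu(E_{1,0})=1$, the expected size of the set is at least $\beta N$. The sets $C_{q,a}$ dominate the rows, and the hubs dominate the columns. The optimum is therefore at most $(m^2+1)N$.

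\emph{Packing.} Use the packing instance. Each column has exactly one neighbor of type $E_*$. Setting $y=1$ on this type and $y=0$ elsewhere is feasible, so $\OPT\ge\beta N$.

On the other hand, every row outside $E_*$ has a neighbor in $\bigcup_{q,a}C_{q,a}$. Summing the constraints of these columns shows that any feasible packing puts total weight at most $m^2N$ outside $E_*$. In the same way, using $C_{1,0}$, it puts weight at most $N$ on $E_{1,0}$. The types $E_*$ and $E_{1,0}$ have equally many nodes, so by \eqref{eq:equal} the expected weight on $E_*$ is also at most $N$. The expected value is at most $(m^2+1)N$. \qed

\section{Proofs of Section \ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Theorem \ref{thm:lp}]
For the lower bound, set $\beta=\lceil\alpha\ln^2\Delta\rceil$ and $m=\lfloor\log_\beta\Delta\rfloor-2$. Since $\alpha\le\Delta^{1/5}$ and $\Delta$ is large, $\log_\beta\Delta\ge4$. Hence $m\ge2$ and $m\ge\frac14\log_\beta\Delta$. Also $m\le\ln\Delta-2$, so $m^2+1<\ln^2\Delta$ and $m\le\beta$. It follows that
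\[
\frac{\beta}{m^2+1}>\alpha
\qquad\text{and}\qquad
m\beta^{m+1}\le\beta^{m+2}\le\Delta .
\]
By Theorem~\ref{thm:lower}, an $\alpha$-approximation needs more than $2m^2-4\ge m^2$ rounds. This is the stated bound because $\log\beta=O(\log(\alpha\log\Delta))$.

For the upper bound, first suppose $\alpha\le\ln\Delta$. Apply Theorem~\ref{thm:upper}(a) with $\varepsilon=\min\{\delta/15,1/10\}$ and $K=(\ln\Delta)^{1/4}$. The ratio is at most $1+\delta$, and the number of rounds is
\[
O\big((\log\Delta/\log\log\Delta)^2+\log^{3/2}\Delta\big)=O\big((\log\Delta/\log\log\Delta)^2\big).
\]
In this range, $\log(\alpha\log\Delta)=\Theta(\log\log\Delta)$.

If $\alpha>\ln\Delta$, apply Theorem~\ref{thm:upper}(b) with $K=\sqrt\alpha/5$, which is at least $\max\{3,\alpha^{1/4}\}$ for large $\Delta$. The ratio is at most $\alpha$, and the number of rounds is $O((\log\Delta/\log\alpha)^2)$. In this range, $\log(\alpha\log\Delta)=\Theta(\log\alpha)$.
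\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mds}]
The lower bound follows from the same choice of $m$ and $\beta$, since $\log(\alpha\log\Delta)=\Theta(\log\alpha)$ here.

For the upper bound, we use randomized rounding as in \cite{KW}. Let $\gamma$ be the size of a minimum dominating set, and let $A$ be the adjacency matrix plus the identity. This LP has at most $\Delta+1$ nonzero entries per row and column, its value is at most $\gamma$, and each node can simulate its own row and column. Put $\alpha'=(\alpha-1)/\ln(\Delta+1)$, which is at least $1+\delta/2$ for large $\Delta$. Theorem~\ref{thm:lp} gives a cover $x$ with $|x|\le\alpha'\gamma$ in $O((\log\Delta/\log\alpha)^2)$ rounds.

Each node $v$ now joins independently with probability $\min\{1,x_v\ln(\Delta+1)\}$. After that, every undominated node joins. Because $x$ is a cover, a given node is undominated after the first step with probability at most $1/(\Delta+1)$. Since $\gamma\ge n/(\Delta+1)$, the expected size is at most
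\[
\alpha'\gamma\ln(\Delta+1)+\frac{n}{\Delta+1}\le\alpha\gamma . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:n}]
Let $\beta=\lceil(\ln n)^{c+1}\rceil$, and let $m$ be the largest integer with $4m^2(m+2)\ln\beta\le\ln n$. Then $m=\Theta((\log n/\log\log n)^{1/3})$. For large $n$, we have $2\le m\le\beta$ and $m^2+1<\ln n$, so $\beta/(m^2+1)>(\ln n)^c$.

The instances of Theorem~\ref{thm:lower} have at most $\beta^{4m^2(m+2)}\le n$ nodes. Take enough disjoint copies to bring the number of nodes into $[n/2,n]$. This preserves the girth and properties (a)--(c) of Lemma~\ref{lem:graph}, with a larger $N$, so the proof of Theorem~\ref{thm:lower} applies unchanged. The number of rounds must therefore exceed $2m^2-4=\Omega((\log n/\log\log n)^{2/3})$.
\end{proof}

\end{document}
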